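# Bootstrapping the Operator Norm: Near-Parametric Rates Under Weak Spectral Decay and Application to Covariance Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The operator norm of a centered average of $n$ random matrices is the standard measure of error for sample covariance matrices. When the population eigenvalues decay like $j^{-2\beta}$ with $\beta>1/2$, the bootstrap is known to approximate its law at a dimension-free rate. However, the known exponents stay below $1/2$, and they vanish as $\beta\downarrow1/2$.

We prove that the rate is $n^{-1/2}$, up to logarithmic factors, for *every* $\beta>1/2$. This holds for Gaussian approximation, the multiplier bootstrap and the empirical bootstrap, with no eigengaps and no independence among coordinates. It follows from a Gaussian coupling of all the leading eigenvalues, valid for sums of random matrices with *arbitrary covariance structure*.

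## 1. Introduction

Many questions of inference for large matrices lead to the statistic
$$T=\|S_n\|_{\rm op},\qquad S_n=\frac1{\sqrt n}\sum_{i=1}^n(X_i-\mathbb EX_i),$$
where $X_1,\dots,X_n$ are i.i.d. symmetric $p\times p$ matrices. The main example is $X_i=Y_iY_i^\top$ for centered vectors $Y_i$ with covariance $\Sigma$. Then $T=\sqrt n\|\widehat\Sigma-\Sigma\|_{\rm op}$, and its quantiles give simultaneous confidence intervals for all eigenvalues of $\Sigma$.

The law of $T$ is less well understood than those of related statistics. For the Frobenius norm, rates of order $n^{-1/2}$ go back to Götze (1979) and Yurinskii (1982). For coordinate-wise maxima, Lopes, Lin and Müller (2020) obtained a dimension-free rate near $n^{-1/2}$ under weak variance decay. More recently, Lopes and Masini (2026) and Chernozhukov et al. (2026) reached $n^{-1/2}$ for unrestricted correlations, with logarithmic dependence on dimension.

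For the operator norm, see Han, Xu and Zhou (2018) and Giessing (2023) for bounds derived from results on suprema. Under the condition $\lambda_j(\Sigma)\asymp j^{-2\beta}$ with $\beta>1/2$, Lopes, Erichson and Mahoney (2023) proved a dimension-free bootstrap rate with exponent $(\beta-1/2)/(6\beta+4)$. Lopes (2022) improved this to
$$d_K\big(\mathcal L(T),\mathcal L(T^*|X)\big)\ \lesssim\ n^{-\frac{\beta-1/2}{2\beta+4+\epsilon}},\tag{1.1}$$
which is the best rate stated for this setting that we know of. For Brownian data, where $\beta=1$, it is about $n^{-1/12}$.

The recent bounds for rectangles, and for convex sets (Ling, 2026), do not close this gap directly. To apply them, one projects onto $k$ principal directions. The approximation error then grows as a power of $k$, while the projection moves $T$ by a power of $1/k$ that degenerates as $\beta\downarrow1/2$. It has therefore remained open whether slow decay really slows down the bootstrap.

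We show that it does not. For every $\beta>1/2$, with high probability,
$$d_K\big(\mathcal L(T),\mathcal L(T^*|X)\big)\ \le\ c\log(n)^c\,n^{-1/2}.\tag{1.2}$$

Our starting point is the localization idea of Lopes, Lin and Müller (2020). They bound the low-variance coordinates from above and the leading coordinates from below, so that the maximum becomes a problem in very few dimensions. For matrices, the low-variance directions cannot be discarded, because the maximizing vector has mass in all of them. They can, however, be *eliminated* by a Schur complement. This leaves a matrix of polylogarithmic size whose entries are power series in $S_n$.

These entries are nonlinear and may be jointly degenerate, so a multivariate Berry–Esseen theorem does not apply. Instead, we construct one coupling under which every low-degree polynomial of $S_n$ is nearly $n^{-1/2}$-close to its Gaussian counterpart.

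**Outline.** Section 2 states the assumptions, and Section 3 the main results. Section 4 treats covariance matrices, and Section 5 concludes. The proofs are in the appendices.

**Notation.** We allow $p=\infty$, in which case matrices are self-adjoint Hilbert–Schmidt operators. The Frobenius norm is $\|\cdot\|_F$. We write $\lambda_j(A)$ for the $j$th largest positive eigenvalue of $A$, or $0$ if there is none. For a scalar random variable, $\|\cdot\|_r$ is the $L^r$ norm. The Kolmogorov distance is $d_K$, and $X$ denotes the sample. The letter $c$ and the symbol $\lesssim$ refer to constants that do not depend on $n$ or $p$.

## 2. Setting and preliminaries

The dimension and the law of $X_1$ may vary with $n$.

**Assumption 2.1** (Data-generating model). The matrices $X_1,\dots,X_n$ are i.i.d. and symmetric. For a fixed $a\ge0$ and some $b>0$,
$$\big\|\,\|X_1-\mathbb EX_1\|_F\big\|_r\le b\,r^a\qquad\text{for all }r\ge1.$$

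Let $\gamma_1\ge\gamma_2\ge\cdots$ be the eigenvalues of the covariance operator of $X_1$ with respect to the Frobenius inner product.

**Assumption 2.2** (Structural assumptions). The number $b$ is fixed, and there are fixed $\alpha,c_0>0$ such that the following hold.

(i) For all $k\ge1$, we have $\sum_{j>k}\gamma_j\le c_0k^{-\alpha}$.

(ii) For $m=\lceil8+2/\alpha\rceil$, there are unit vectors $u_1,\dots,u_m$ such that the covariance matrix of $(u_j^\top X_1u_j)_{j\le m}$ has smallest eigenvalue at least $1/c_0$.

**Remarks.** The exponent $\alpha$ may be arbitrarily small. Part (ii) concerns a fixed number of directions, and the covariance operator may be singular. Assumption 2.2 is used only to bound the density of the Gaussian limit.

The next result shows that part (i) is inherited from the decay of $\Sigma$.

**Proposition 2.1.** *Let $X_1=Y_1Y_1^\top$, where $Y_1$ is centered with covariance $\Sigma$. If $\mathbb E|Y_1|^6\lesssim1$ and $\lambda_j(\Sigma)\lesssim j^{-2\beta}$ for a fixed $\beta>1/2$, then Assumption 2.2(i) holds with $\alpha=(2\beta-1)/4$.*

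## 3. Main results

### 3.1. Gaussian approximation

Let $G$ be a centered Gaussian matrix with the same covariance as $X_1$, and put $\tilde T=\|G\|_{\rm op}$.

**Theorem 3.1** (Coupling). *Suppose Assumption 2.1 holds and $n\ge3$. There are a constant $c$ depending only on $a$, and a coupling of $S_n$ and $G$, such that with probability at least $1-cn^{-4}$,*
$$\big|\lambda_j(\pm S_n)\vee t-\lambda_j(\pm G)\vee t\big|\ \le\ c\,b\Big(\frac bt\Big)^6\frac{\log(n)^c}{\sqrt n}$$
*for all $j\ge1$, all $t\in(0,b]$, and both signs.*

**Theorem 3.2** (Gaussian approximation). *Under Assumptions 2.1 and 2.2,*
$$d_K\big(\mathcal L(T),\mathcal L(\tilde T)\big)\lesssim\log(n)^c\,n^{-1/2}.$$

**Remarks.** The exponent $1/2$ is optimal. If $X_1$ is an $m\times m$ diagonal matrix of independent signs, then $T$ is bounded in probability and lies in $n^{-1/2}\mathbb Z$. It therefore has an atom of size $\gtrsim n^{-1/2}$, while $\tilde T$ is continuous.

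### 3.2. Bootstrap approximation

Let $X_1^*,\dots,X_n^*$ be sampled with replacement from the data, and let $\xi_1,\dots,\xi_n$ be independent standard normal variables. Define
$$S_n^*=\frac1{\sqrt n}\sum_{i=1}^n(X_i^*-\bar X),\qquad S_n^\star=\frac1{\sqrt n}\sum_{i=1}^n\xi_i(X_i-\bar X),$$
and let $T^*$ and $T^\star$ be their operator norms.

**Theorem 3.3** (Bootstrap approximation). *Under Assumptions 2.1 and 2.2, the bound (1.2) holds with probability at least $1-c/n$, both for $T^*$ and for $T^\star$.*

**Remarks.** Away from zero, no rate of decay is needed. Suppose Assumption 2.1 holds with $b$ fixed, and let $t_1>t_0>0$ be constants with $\mathbb P(\tilde T\le t_0)\gtrsim1$. Then Theorems 3.2 and 3.3 hold without Assumption 2.2, provided the supremum defining $d_K$ is restricted to $[t_1,\infty)$. If the law of $X_1$ does not vary with $n$, every $t_0>0$ qualifies.

Several ingredients of the proofs are borrowed. The coupling follows the martingale embedding method of Eldan, Mikulincer and Zhai (2020), in which a random diffusion coefficient is replaced by a deterministic one. They bound the Euclidean coupling error, which depends on dimension. We embed through Wright–Fisher diffusions and bound the error after applying a polynomial. The resulting drift is controlled by an inequality from the theory of algorithmic stability (Bousquet, Klochkov and Zhivotovskiy, 2020). Schur complements are a standard tool for outlying eigenvalues, as in Paul (2007).

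## 4. Example with covariance matrices

Let $Y_1,\dots,Y_n$ be centered i.i.d. vectors with covariance $\Sigma$, and put $\widehat\Sigma=n^{-1}\sum_iY_iY_i^\top$. Proposition 2.1 gives the following consequence of the main results.

**Corollary 4.1.** *Fix $\beta>1/2$, $a\ge0$ and $c_0>0$, and let $m=\lceil8+8/(2\beta-1)\rceil$. Suppose that $\||Y_1|^2\|_r\le c_0r^a$ for all $r\ge1$, and $\lambda_j(\Sigma)\le c_0j^{-2\beta}$ for all $j$. Suppose also that, for some unit vectors $u_j$, the covariance matrix of $(\langle Y_1,u_j\rangle^2)_{j\le m}$ has smallest eigenvalue at least $1/c_0$. Then Theorems 3.2 and 3.3 apply to $T=\sqrt n\|\widehat\Sigma-\Sigma\|_{\rm op}$.*

**Remarks.** Consider the usual model $Y_1=\Sigma^{1/2}Z$ with $\lambda_j(\Sigma)\asymp j^{-2\beta}$ and $p\ge m$. Here $Z$ has independent, standardized, uniformly sub-Gaussian entries with kurtosis bounded away from $1$. For symmetric $B$,
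$$\operatorname{var}(Z^\top BZ)=2\sum_{i\ne j}B_{ij}^2+\sum_i(\mathbb EZ_i^4-1)B_{ii}^2\gtrsim\|B\|_F^2.$$
So the hypotheses hold with $u_j$ the leading eigenvectors of $\Sigma$.

The range of $\beta$ cannot be enlarged for Gaussian approximation. If $\beta\le1/2$, $Z$ is Gaussian and $p\to\infty$, then $T$ grows like $\operatorname{tr}(\Sigma)/\sqrt n$, while $\tilde T$ has order $\sqrt{\operatorname{tr}(\Sigma)}$.

## 5. Conclusions

In the trace-class range, the speed of spectral decay affects only the constants in our bounds for the operator norm. The reason is that low-variance directions act on the leading eigenvalues through a rapidly convergent series, whose terms can all be coupled at a nearly parametric rate. We have not optimized the logarithmic factors or the power of $b/t$, and the sharp dependence on a growing effective rank is not determined here.

# Supplementary Material

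**Organization of appendices.** Appendix A proves Proposition 2.1, Appendix B proves Theorem 3.1, and Appendix C proves Theorems 3.2 and 3.3. Technical lemmas are in Appendix D, and cited results are stated in Appendix E.

**General remarks and notation.** By enlarging constants, we may assume that $n$ is large. Put $q=\lceil20\log n\rceil$.

Let $E$ be a finite-dimensional Euclidean space with norm $|\cdot|$, and let $\mathcal F_0$ be a $\sigma$-field. We call $\mathcal F_0$-measurable random probability measures $\nu_1,\dots,\nu_n$ on $E$ *admissible* if:

- they are independent, and each takes finitely many values;
- each value has mean zero and finite support in the unit ball.

A *sum drawn from* $(\nu_i)$ is $S=n^{-1/2}\sum_iU_i$, where the $U_i\sim\nu_i$ are independent given $\mathcal F_0$. Unconditionally, the $U_i$ are also independent and centered. We write $\mathcal C=\operatorname{cov}(S)$, so that $\operatorname{tr}\mathcal C\le1$.

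## Appendix A: Proof of Proposition 2.1

Let $\Pi$ project onto the $d=\lfloor\sqrt k\rfloor$ leading eigenvectors of $\Sigma$. The matrices $\Pi A\Pi$ form a space of dimension at most $k$, so
$$\sum_{j>k}\gamma_j\le\mathbb E\|X_1-\Pi X_1\Pi\|_F^2=\mathbb E\big(|Y_1|^4-|\Pi Y_1|^4\big)\le2\,\mathbb E\big[|Y_1|^3|Y_1-\Pi Y_1|\big].$$
By the Cauchy–Schwarz inequality, this is $\lesssim(\sum_{j>d}\lambda_j(\Sigma))^{1/2}\lesssim k^{-(2\beta-1)/4}$. ∎

## Appendix B: Proof of Theorem 3.1

We may take $\mathbb EX_1=0$ and $b=1$. Put $K=eq^a$. The $q$th moment bound gives
$$\mathbb P(\|X_1\|_F>K)\le e^{-q},\qquad\mathbb E\big[\|X_1\|_F^21\{\|X_1\|_F>K\}\big]\le K^2e^{-q}.$$
Truncate at $K$, approximate by a simple function, and center. This yields a centered, finitely valued function $X_i'$ of $X_i$ with
$$\|X_i'\|_F\le2K,\qquad\mathbb E\|X_i-X_i'\|_F^2\le n^{-10}.\tag{B.1}$$

Let $S'=n^{-1/2}\sum_iX_i'$, and let $(G,G')$ be jointly Gaussian with the covariance of $(X_1,X_1')$. Each of $\|S_n-S'\|_F$ and $\|G-G'\|_F$ is at most $1/n$ with probability at least $1-n^{-8}$.

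Apply Proposition B.2 below, with every $\nu_i$ equal to the law of $X_1'/(2K)$. It couples $S'$ and $G'$ with eigenvalue error at most $\eta_nt^{-6}$, where
$$\eta_n=(2K)^7q^{45}n^{-1/2}.$$
Gluing the three couplings and using Weyl's inequality proves the theorem. ∎

### B.1. Coupling polynomials

**Proposition B.1.** *Let $(\nu_i)$ be admissible. On an extension of the probability space, there are a sum $S$ drawn from $(\nu_i)$ and a vector $G\sim N(0,\mathcal C)$, independent of $\mathcal F_0$, with the following property.*

*Let $\Lambda\ge1$, and let $\mathsf N$ be any norm on $E$ satisfying*
$$\mathsf N(\cdot)\le\Lambda|\cdot|,\qquad\|\mathsf N(S)\|_{2q^2}\le1,\qquad\|\mathsf N(G)\|_{2q^2}\le1.\tag{B.2}$$
*Then for $1\le j\le q$, every $j$-linear form with $|f(x_1,\dots,x_j)|\le\prod_l\mathsf N(x_l)$ satisfies*
$$\|f(S,\dots,S)-f(G,\dots,G)\|_q\le\Lambda^3q^{2j+8}n^{-1/2}.$$

*Proof.* **Construction.** Given $\mathcal F_0$, run independent Wright–Fisher diffusions $(\nu_{i,s})_{s\ge0}$ started at $\nu_i$ (Lemma E.1). These processes are also independent unconditionally.

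Let $\mu_{i,s}$ and $C_{i,s}$ be the mean and covariance of $\nu_{i,s}$. Then $|\mu_{i,s}|\le1$ and $\operatorname{tr}C_{i,s}\le1$. Moreover, $\mu_i$ is a continuous martingale with $\mu_{i,0}=0$ and $d\langle\mu_i\rangle_s=C_{i,s}ds$.

The second moment of $\nu_{i,s}$ is also a martingale. Hence $\mathbb EC_{i,s}=\mathbb EC_{i,0}-\int_0^s\mathbb EC_{i,r}dr$, which gives $\mathbb EC_{i,s}=e^{-s}\mathbb EC_{i,0}$. It follows that $\nu_{i,s}$ converges to a point mass, whose location has conditional law $\nu_i$.

For $s\in[0,\infty]$, define
$$S(s)=n^{-1/2}\sum_i\mu_{i,s},\qquad\widehat C_s=n^{-1}\sum_iC_{i,s}.$$
Then $S=S(\infty)$ is a sum drawn from $(\nu_i)$, and $\mathbb E\widehat C_s=e^{-s}\mathcal C$.

Let $W'$ be an independent Brownian motion in $E$, and let $Q_s$ project onto $\ker\widehat C_s$. With $+$ denoting the pseudoinverse, put
$$dW_s=(\widehat C_s^{1/2})^+dS(s)+Q_s\,dW_s'.$$
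By Lévy's characterization, $W$ is a Brownian motion independent of $\mathcal F_0$. Also, $dS(s)=\widehat C_s^{1/2}dW_s$. Set
$$G(s)=\int_0^se^{-r/2}\mathcal C^{1/2}dW_r,\qquad G=G(\infty).$$

**Decomposition.** We may assume that $f$ is symmetric. Write
$$f(x)=f(x,\dots,x),\qquad f_y(x)=f(y,x,\dots,x),\qquad H(x)=f(\cdot,\cdot,x,\dots,x).$$
Let $D_j$ be the supremum of $\|f(S(s))-f(G(s))\|_q$ over finite $s$ and over all forms of degree $j$ as in the statement. Put $D_0=D_{-1}=0$.

By Itô's formula, the difference at any finite time equals $\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where the integrals run up to that time:
$$\begin{aligned}
\mathrm I&=j\int f_{dS(s)-dG(s)}(S(s)),\\
\mathrm{II}&=j\int\big[f_{dG(s)}(S(s))-f_{dG(s)}(G(s))\big],\\
\mathrm{III}&=\tbinom j2\int\big\langle H(S(s)),\widehat C_s-e^{-s}\mathcal C\big\rangle\,ds,\\
\mathrm{IV}&=\tbinom j2\int e^{-s}\big\langle H(S(s))-H(G(s)),\mathcal C\big\rangle\,ds.
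\end{aligned}$$

We use two elementary bounds. Jensen's inequality gives $\|\mathsf N(S(s))\|_{2q^2}\le1$, and $\operatorname{tr}\widehat C_s$ lies in $[0,1]$ with mean at most $e^{-s}$. Therefore, for $0\le l\le q$,
$$\|\mathsf N(S(s))^l\|_{2q}\le1,\qquad\|\operatorname{tr}\widehat C_s\|_{2q}\le\|(\operatorname{tr}\widehat C_s)^{1/2}\|_{2q}\le e^{-s/(2q)}.\tag{B.3}$$

**The term I.** Let $\delta_s=\|\widehat C_s^{1/2}-e^{-s/2}\mathcal C^{1/2}\|_{\rm op}$. The integrand against $dW_s$ has length at most $j\Lambda\mathsf N(S(s))^{j-1}\delta_s$. By Lemma D.1 and (B.3),
$$\|\delta_s\|_{2q}\le\min\{cq^2n^{-1/2},\,2e^{-s/(2q)}\}.$$
Splitting the integral at $s=q^2$ gives $\int_0^\infty\|\delta_s\|_{2q}^2ds\le cq^6/n$. Lemma E.2 and Hölder's inequality yield
$$\|\mathrm I\|_q\le\Lambda q^5n^{-1/2}.$$

**The terms II and IV.** Let $\mathbb E_y$ denote integration over an independent $y\sim N(0,\mathcal C)$, so that $\mathbb E_y\mathsf N(y)^2\le1$. The integrand of II against $dW_s$ has squared length
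$$j^2e^{-s}\,\mathbb E_y\big[f_y(S(s))-f_y(G(s))\big]^2.$$
For fixed $y$, the bracket has $L^q$ norm at most $\mathsf N(y)D_{j-1}$. Minkowski's inequality and Lemma E.2 give $\|\mathrm{II}\|_q\le cq^{3/2}D_{j-1}$.

Similarly, $\langle H(x),\mathcal C\rangle=\mathbb E_yf(y,y,x,\dots,x)$, and so $\|\mathrm{IV}\|_q\le q^2D_{j-2}$.

**The term III.** Fix $s$ and let $j\ge2$. Let $\rho$ be the radial retraction onto $\{\mathsf N\le2\}$, which is $2$-Lipschitz for $\mathsf N$. Put $\bar H=H\circ\rho$ and $\kappa=q2^j\Lambda^3$. By multilinearity,
$$\|\bar H(x)\|_{\rm op}\le\kappa,\qquad\|\bar H(x)-\bar H(x')\|_{\rm op}\le\kappa|x-x'|.$$
Consider the following functions of the independent pairs $(\mu_{l,s},C_{l,s})$:
$$g_i=\big\langle\bar H\big(S(s)-n^{-1/2}\mu_{i,s}\big),\,C_{i,s}-\mathbb EC_{i,s}\big\rangle.$$
The first factor does not involve the $i$th pair, so $g_i$ has mean zero given the other pairs. The second factor has trace norm at most $2$. Thus $|g_i|\le2\kappa$, and changing one of the other pairs changes $g_i$ by at most $4\kappa n^{-1/2}$. Lemma E.3 gives
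$$\Big\|n^{-1}\sum_ig_i\Big\|_q\le cq^2\kappa n^{-1/2}.$$

Restoring $\mu_{i,s}$ inside $\bar H$ changes this average by at most $2\kappa n^{-1/2}$. Replacing $\bar H$ by $H$ changes it by at most $4\Lambda^2\mathsf N(S(s))^j1\{\mathsf N(S(s))>2\}$, whose $L^q$ norm is at most $4\Lambda^22^{j-2q}$.

Hence the integrand of III has $L^q$ norm at most $cq^2\kappa n^{-1/2}$. By (B.3), this norm is also at most $2\Lambda^2e^{-s/(2q)}$. Splitting at $s=q^2$ gives
$$\|\mathrm{III}\|_q\le cq^72^j\Lambda^3n^{-1/2}.$$

**Conclusion.** With $\eta=\Lambda^3q^8n^{-1/2}$, we have shown that
$$D_j\le2^j\eta+cq^{3/2}D_{j-1}+q^2D_{j-2}.$$
For large $q$, induction gives $D_j\le q^{2j}\eta$. Let $s\to\infty$ and apply Fatou's lemma. ∎

### B.2. Localizing the leading eigenvalues

**Proposition B.2.** *Suppose $E$ is a space of symmetric matrices with the Frobenius norm. With probability at least $1-n^{-5}$, the pair in Proposition B.1 satisfies*
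$$|\lambda_j(\pm S)\vee t-\lambda_j(\pm G)\vee t|\le q^{45}t^{-6}n^{-1/2}$$
*for all $j\ge1$, all $t\in(0,1]$, and both signs.*

*Proof.* First fix $t\in[n^{-1/4},1]$, and put $\tau=t/(2q^5)\ge n^{-1/2}$. The matrix $V=n^{-1}\sum_i\mathbb EU_i^2$ has trace at most $1$. Let $\Pi$ be its spectral projector for eigenvalues above $\tau^2$, which has rank $k\le\tau^{-2}$. Write $A_{11},A_{12},A_{21},A_{22}$ for the blocks of a matrix $A$ relative to $\Pi$ and $I-\Pi$.

**The low-variance block.** We have $n^{-1}\sum_i\mathbb E[(U_i)_{22}^2]\preceq V_{22}\preceq\tau^2I$. Lemma E.4 and the bounded differences inequality give, for $u\ge1$,
$$\mathbb P(\|S_{22}\|_{\rm op}>4\tau u)\le16ne^{-u},\qquad\mathbb P(\|S\|_F>1+u)\le e^{-u^2/2}.$$
The same bounds hold for normalized sums of independent copies of $S$. By the central limit theorem, they also hold for $G$. Integrating these tails shows that (B.2) holds with $\Lambda=1/\tau$ for the norm
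$$\mathsf N(A)=q^{-3}\max\{\|A\|_F,\ \|A_{22}\|_{\rm op}/\tau\}.$$

**The Schur complement.** Put $P_1(A)=A_{11}$ and $P_l(A)=A_{12}A_{22}^{l-2}A_{21}$ for $l\ge2$. For $z>\|A_{22}\|_{\rm op}$, define the $k\times k$ matrix
$$M_z(A)=A_{11}+A_{12}(z-A_{22})^{-1}A_{21}=\sum_{l\ge1}z^{1-l}P_l(A).$$
Each entry of $P_l$ comes from an $l$-linear form of norm at most $q^{3l}\tau^{l-2}$ relative to $\mathsf N$. For $l\le q$, Proposition B.1 and Minkowski's inequality give
$$\big\|\,\|P_l(S)-P_l(G)\|_F\big\|_q\le k\,q^{5l+8}\tau^{l-5}n^{-1/2}\le q^8\tau^{-7}(t/2)^ln^{-1/2}.$$
By Markov's inequality, with probability at least $1-3e^{-q}$, we have $\mathsf N(S)\vee\mathsf N(G)\le e$ and
$$\sum_{l\le q}t^{1-l}\|P_l(S)-P_l(G)\|_F\le2^7e\,q^{43}t^{-6}n^{-1/2}.$$

On this event, each $A\in\{S,G\}$ satisfies $\|A_{22}\|_{\rm op}\le t/q$ and $\|A\|_F\le eq^3$. So for $z\ge t$, the terms with $l>q$ contribute at most $1/(tn)$ to $M_z(A)$. Therefore
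$$\sup_{z\ge t}\|M_z(S)-M_z(G)\|_{\rm op}\le\varepsilon:=q^{44}t^{-6}n^{-1/2}.\tag{B.4}$$

**Comparing eigenvalues.** For $z\ge t$ and $A\in\{S,G\}$, the matrix $A-z$ is congruent to $(M_z(A)-z)\oplus(A_{22}-z)$. The second summand is negative definite, so
$$\lambda_j(A)>z\quad\Longleftrightarrow\quad\lambda_j(M_z(A))>z.$$
Also, $M_z(A)$ is nonincreasing in $z$.

Take $z=\lambda_j(G)\vee t$. If $\lambda_j(S)>z+\varepsilon$, then
$$\lambda_j(M_z(S))\ge\lambda_j(M_{z+\varepsilon}(S))>z+\varepsilon.$$
By (B.4), this gives $\lambda_j(M_z(G))>z$ and hence $\lambda_j(G)>z$, a contradiction. Exchanging $S$ and $G$, we obtain $|\lambda_j(S)\vee t-\lambda_j(G)\vee t|\le\varepsilon$. Since $P_l(-A)=(-1)^lP_l(A)$, the same event handles the other sign.

Finally, take a union bound over dyadic $t\in[n^{-1/4},1]$. The quantity $|x\vee t-y\vee t|$ is nonincreasing in $t$, so passing to all $t\in[2n^{-1/4},1]$ costs a factor $2^6$. For smaller $t$, the claim follows from $\|S\|_F\vee\|G\|_F\le eq^3$. ∎

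## Appendix C: Proofs of Theorems 3.2 and 3.3

We keep the normalization and notation from the start of Appendix B. Define the strictly increasing, $1$-Lipschitz function
$$\phi(x)=\int_0^x(s\wedge1)^6ds.$$
For $x,y\ge0$,
$$|x\vee t-y\vee t|\le\eta t^{-6}\ \text{ for all }t\in(0,1]\quad\Longrightarrow\quad|\phi(x)-\phi(y)|\le2^7\eta.\tag{C.1}$$
Indeed, if $x>y$, take $t=(x\wedge1)/2$. Then $x\vee t-y\vee t\ge(x-y)/2$, while $\phi(x)-\phi(y)\le(2t)^6(x-y)$.

For random matrices $A$ and $B$, let $\varrho(A,B)$ be the Lévy–Prokhorov distance between the laws of $\phi(\|A\|_{\rm op})$ and $\phi(\|B\|_{\rm op})$. Lemma D.2 shows that $\phi(\tilde T)$ has a bounded density, so
$$d_K\big(\mathcal L(\|A\|_{\rm op}),\mathcal L(\tilde T)\big)\lesssim\varrho(A,G).\tag{C.2}$$

*Proof of Theorem 3.2.* The coupling in Appendix B and (C.1) give $\varrho(S_n,G)\lesssim\eta_n$. Apply (C.2). ∎

*Proof of Theorem 3.3.* Let $\varrho_X$ denote the same distance for conditional laws given the data. With independent signs $\epsilon_i$, put
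$$R=n^{-1/2}\sum_i\epsilon_iX_i,\qquad\Gamma=n^{-1/2}\sum_i\xi_iX_i.$$
By (C.2), Theorem 3.2 and the triangle inequality, it suffices to bound each of
$$\mathrm I'=\varrho_X(S_n^*,S_n^\star),\quad\mathrm{II}'=\varrho_X(S_n^\star,\Gamma),\quad\mathrm{III}'=\varrho_X(\Gamma,R),\quad\mathrm{IV}'=\varrho_X(R,G)$$
by $c\eta_n$, with probability at least $1-c/n$.

With that probability, we have $\max_i\|X_i\|_F\le K$ and $\|S_n\|_F\le3Kq$. The second bound follows from (B.1) and the bounded differences inequality. Fix such data.

- For $\mathrm I'$, apply Proposition B.2 and (C.1), with every $\nu_i$ equal to the empirical law of $(X_l-\bar X)/(2K)$. The corresponding Gaussian law is that of $S_n^\star/(2K)$.
- For $\mathrm{II}'$, note that $\Gamma-S_n^\star=n^{-1/2}\zeta S_n$ with $\zeta$ standard normal.
- For $\mathrm{III}'$, argue as for $\mathrm I'$, with the deterministic measures $\nu_i$ uniform on $\{\pm X_i/(2K)\}$.

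For $\mathrm{IV}'$, regard the data as random again. Take $\mathcal F_0=\sigma(X)$, and let $\nu_i$ be uniform on $\{\pm X_i'/(2K)\}$. These measures are admissible. Proposition B.2 couples $R'=n^{-1/2}\sum_i\epsilon_iX_i'$ with a copy of $G'$ that is *independent of the data*.

By Markov's inequality, with probability at least $1-n^{-2}$, the conditional failure probability of this coupling is at most $n^{-3}$. Then (C.1) gives $\varrho_X(R',G')\lesssim\eta_n$. Lastly, (B.1) implies $\varrho(G,G')\le1/n$, and also $\varrho_X(R,R')\le1/n$ with probability at least $1-n^{-2}$. ∎

**The case without Assumption 2.2.** The function $F(t)=\mathbb P(\tilde T\le t)$ is log-concave, since Gaussian measures are log-concave. Its derivative on $[(t_0+t_1)/2,\infty)$ is therefore at most $2\log(1/F(t_0))/(t_1-t_0)$. As $\phi'$ is bounded below there, (C.2) holds for thresholds in $[t_1,\infty)$. The bounds on $\varrho$ and $\varrho_X$ used only Assumption 2.1, so the remark after Theorem 3.3 follows.

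## Appendix D: Technical lemmas

**Lemma D.1.** *Let $C_1,\dots,C_n$ be independent positive semidefinite operators on $E$ with $\operatorname{tr}C_i\le1$. Put $\widehat C=n^{-1}\sum_iC_i$ and $C=\mathbb E\widehat C$. Then*
$$\big\|\,\|\widehat C^{1/2}-C^{1/2}\|_{\rm op}\big\|_{2q}\le cq^2n^{-1/2}.$$

*Proof.* We use the regularized error familiar from kernel ridge regression,
$$\theta(\lambda)=\|(C+\lambda)^{-1/2}(\widehat C-C)(C+\lambda)^{-1/2}\|_{\rm op}.$$
It is nonincreasing in $\lambda$, and $\theta(\lambda)\le2\theta(1)/\lambda$ for $\lambda\ge1$.

Fix $\lambda\in[1/n,1]$ and put $v=1/(n\lambda)$. The operators $B_i=n^{-1}(C+\lambda)^{-1/2}C_i(C+\lambda)^{-1/2}$ satisfy
$$0\preceq B_i\preceq vI,\qquad\sum_i\mathbb EB_i^2\preceq v\,C(C+\lambda)^{-1}.$$
The last operator has norm at most $v$ and trace at most $vn$.

Apply Lemma E.4 to $B_i-\mathbb EB_i$ with $u=q^2$, take a union bound over dyadic $\lambda$, and use monotonicity. With probability at least $1-n^2e^{-q^2}$,
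$$\theta(\lambda)\le cq(n\lambda)^{-1/2}\le1/2\qquad\text{for all }\lambda\in[q^4/n,1].$$

Now use the identity
$$\widehat C^{1/2}-C^{1/2}=\frac1\pi\int_0^\infty\lambda^{1/2}\big[(C+\lambda)^{-1}-(\widehat C+\lambda)^{-1}\big]\,d\lambda.$$
The bracket always has norm at most $1/\lambda$. When $\theta(\lambda)\le1/2$, its norm is at most $2\theta(\lambda)/\lambda$. On the event above, each of the ranges $(0,q^4/n)$, $[q^4/n,1]$ and $(1,\infty)$ therefore contributes at most $cq^2n^{-1/2}$.

Off that event, the norm is at most $1$, which adds at most $1/n$ in $L^{2q}$. ∎

**Lemma D.2.** *Under Assumptions 2.1 and 2.2, the variable $\tilde T$ has a density bounded by $c(t\wedge1)^6$.*

*Proof.* Let $t\le1$, and choose $k\lesssim t^{-2/\alpha}$ with $\sum_{j>k}\gamma_j\le t^2/4$. Write $\|G\|_F^2=\sum_j\gamma_j\zeta_j^2$ with independent standard normal $\zeta_j$. Markov's inequality for the terms $j>k$ gives
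$$F(t)\ge\mathbb P(\|G\|_F\le t)\ge\tfrac12\,\mathbb P\Big(\zeta_1^2\le\frac{t^2}{2\sum_j\gamma_j}\Big)^k\ge\tfrac12(t/c)^k.$$
Thus $\log(1/F(t))\lesssim t^{-1-2/\alpha}$.

By log-concavity, $F$ is locally absolutely continuous on $(0,\infty)$. Moreover, $F'/F$ is nonincreasing and at most $(2/t)\log(1/F(t/2))$. Therefore
$$F'(t)\lesssim F(t)\,(t\wedge1)^{-2-2/\alpha}.$$

By Assumption 2.2(ii), the vector $(u_j^\top Gu_j)_{j\le m}$ has a bounded density. Hence $F(t)\lesssim(t\wedge1)^m$, which also rules out an atom at zero. Since $m\ge8+2/\alpha$, the result follows. ∎

## Appendix E: Background results

**Lemma E.1** (Wright–Fisher diffusion; Ethier and Kurtz, 1986, Chapters 8 and 10). *For any probability vector $w(0)$ on a finite set, there is a continuous martingale $w(s)$ in the probability simplex such that*
$$d\langle w_x,w_y\rangle_s=\big(w_x1\{x=y\}-w_xw_y\big)\,ds.$$

The next statement combines the Burkholder–Davis–Gundy inequality, with the constant in Carlen and Krée (1991), and Minkowski's inequality.

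**Lemma E.2.** *For a Brownian motion $W$, a predictable process $h$, and $r\ge2$,*
$$\Big\|\int\langle h_s,dW_s\rangle\Big\|_r\le c\sqrt r\,\Big(\int\big\||h_s|\big\|_r^2\,ds\Big)^{1/2}.$$

**Lemma E.3** (Bousquet, Klochkov and Zhivotovskiy, 2020, Theorem 4). *Let $g_1,\dots,g_n$ be functions of independent variables $Z_1,\dots,Z_n$, with $n\ge2$. Suppose $|g_i|\le M$ and $\mathbb E[g_i\mid(Z_l)_{l\ne i}]=0$. Suppose also that changing one $Z_l$ with $l\ne i$ changes $g_i$ by at most $\Delta$. Then for $r\ge2$,*
$$\Big\|\sum_ig_i\Big\|_r\le c\big(rn\Delta\log n+M\sqrt{rn}\big).$$

**Lemma E.4** (Bernstein's inequality; Tropp, 2015, Theorem 7.7.1; Minsker, 2017). *Let $B_i$ be independent centered symmetric matrices with $\|B_i\|_{\rm op}\le L$ and $\sum_i\mathbb EB_i^2\preceq V\preceq vI$. Then for $u\ge1$,*
$$\mathbb P\Big(\Big\|\sum_iB_i\Big\|_{\rm op}>2(\sqrt{vu}+Lu)\Big)\le8\Big(1+\frac{\operatorname{tr}V}v\Big)e^{-u}.$$

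This form follows by applying the cited theorem to $\pm B_i\oplus0$ with variance bound $V\oplus v$. It extends to $p=\infty$ by finite-dimensional compression.
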